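\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\renewcommand{\P}{\mathbb P}
\newcommand{\cU}{\mathcal U}
\newcommand{\cE}{\mathcal E}
\newcommand{\ex}{\mathbf e}
\newcommand{\La}{\Lambda}
\newcommand{\Lb}{\overline\Lambda}
\newcommand{\vt}{\vartheta}
\newcommand{\vp}{\varpi}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\pr}{\noindent\textit{Proof.}\hspace{2mm}}
\newcommand{\qed}{\hfill$\square$\bigbreak}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}

\title{Thomae type formulas for quartic surfaces and cubic fourfolds,
and the inverses of their period maps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove Thomae type formulas for all smooth quartic surfaces and all smooth
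cubic fourfolds. They identify theta constants of the intermediate Jacobian of
a cyclic cover with roots of Borcherds products evaluated at the periods of the
branch hypersurface. As an application we invert both period maps, on their
full period domains of dimensions $19$ and $20$. The equation of the
hypersurface is obtained by an explicit algebraic procedure from these roots
and their derivatives.
\end{abstract}

\tableofcontents

\section{Introduction}
Let $\tau$ be the period ratio of the Legendre curve $s^2=t(1-t)(1-\lambda t)$,
and put $\omega=\int_0^1dt/s$. Jacobi's formula states that
\[
\vt_{00}^4(\tau)=\frac{\omega^2}{\pi^2},\qquad
\vt_{01}^4(\tau)=(1-\lambda)\frac{\omega^2}{\pi^2},\qquad
\vt_{10}^4(\tau)=\lambda\frac{\omega^2}{\pi^2}.
\]
The left hand sides are infinite products in $e^{\pi i\tau}$, and their ratios
give back the equation of the curve. Thomae \cite{To} extended the formula to
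hyperelliptic curves.

Results of this kind for K3 surfaces concern special families. For double
planes branched along six lines, which have four moduli, Matsumoto \cite{Ma}
inverted the period map, and Matsumoto and Terasoma \cite{MT2} proved a Thomae
type formula. For lattice polarized families we refer to \cite{CD,Na}, and to
\cite{CMW1,Sa,CMW2}, which reach ten moduli. For quartic surfaces and cubic
fourfolds the Torelli theorems show that an inverse exists, but to our
knowledge no global expression for it has been given.

In this paper we treat these two families. Let $X=\{F=0\}$ be
\[
\text{(Q) a smooth quartic in $\P^3$,}\qquad\text{or}\qquad
\text{(C) a smooth cubic in $\P^5$.}
\]
Let $Y$ be the double cover of $\P^3$, respectively the cyclic triple cover of
$\P^5$, branched along $X$, and let $\rho$ generate its covering group. The
intermediate Jacobian of $Y$ is a principally polarized abelian variety of
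dimension $10$, respectively $21$. The main theorem involves the following
objects.
\begin{enumerate}
\item $\omega(F)$ is the period vector of $X$, and $\Delta(F)$ is the
discriminant.
\item $\Pi$ is the matrix of $A$-periods of $Y$ defined in \S\ref{periods}.
\item $\vt(p)$ is the theta constant of the intermediate Jacobian at a fixed
point $p$ of $\rho$. It vanishes identically unless $p$ is admissible in the
sense of \S\ref{theta}.
\item $\Psi_p$ is a Borcherds product on the period domain of $X$. It is the
quasi-pullback of Borcherds' form $\Phi_{12}$ along $D_4\oplus A_3$ in case
(Q), of weight $30$, and along $A_2^{\oplus3}$ in case (C), of weight $21$.
\end{enumerate}
Theorem \ref{main} asserts that, for every admissible $p$ and up to roots of
unity,
\begin{align}
\text{(Q)}\qquad\vt(p)^4&=c_Q\,(\det\Pi)^2\,\Psi_p(\omega(F)),\label{TQ}\\
\text{(C)}\qquad\vt(p)^3&=c_C\,(\det\Pi)^{3/2}\Delta(F)^{1/4}\,
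\Psi_p(\omega(F)).\label{TC}
\end{align}
Here $c_Q$ and $c_C$ are nonzero absolute constants, which we do not evaluate.

The closest earlier work concerns cubic surfaces. Allcock, Carlson and Toledo
\cite{ACT} introduced the triple cover and compared its homology modulo
$1-\rho$ with that of the surface. Matsumoto and Terasoma \cite{MT1} identified
the cubes of the theta constants at the fixed points of $\rho$ with Coble's
polynomials, by means of a Prym variety. We take our choice of theta constants
from these papers. A different relation between Borcherds products and theta
constants, for K3 surfaces with involution, is due to Ma and Yoshikawa
\cite{MY}.

Our proof uses no parametrization of the theta divisor. The quotient of the two
sides of (\ref{TQ}) or (\ref{TC}) is a modular function on the period domain of
$X$. A study of nodal degenerations confines its poles to Heegner divisors of
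small norm. The key point is that these divisors are too small to carry the
poles. We show this by restricting to them and applying the degree formula of
\cite{Br,BK,Ku}.

As an application, we invert the two period maps in \S\ref{inverse}. The roots
of the $\Psi_p$ yield projective equations of the intermediate Jacobian of $Y$.
Their derivatives yield its infinitesimal variation, and from it we recover $F$
by the method of Carlson--Griffiths \cite{CG} and Donagi \cite{Do}. The result,
Theorem \ref{inv}, holds for every smooth $X$. For quartics it uses a fact of
separate interest: the theta divisor of every smooth quartic double solid has a
point of multiplicity four whose tangent cone is the symmetric $4\times4$
determinant (Proposition \ref{cone}).

\section{Two families of hypersurfaces and their cyclic covers}
\subsection{Period maps of the hypersurfaces}
Let $2k=\dim X$, let $d=\deg F$, let $\ell$ be the order of $\rho$, and let $g$
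be the dimension of the intermediate Jacobian of $Y$. We use the following
table.
\[
\begin{array}{c|cccccccc}
 &k&d&\ell&m&g&\deg\Delta&L&R\\ \hline
\text{(Q)}&1&4&2&4&10&108&\langle4\rangle&D_4\oplus A_3\\
\text{(C)}&2&3&3&3&21&192&A_2&A_2^{\oplus3}
\end{array}
\]
Put $S=\C[x_0,\dots,x_{2k+1}]$ and $\cU=\{F\in S_d\mid\Delta(F)\ne0\}$. The
group $\pi_1(\cU)$ is generated by the meridians of the discriminant, and these
are all conjugate. We write $\ex[x]=e^{2\pi ix}$. In a lattice, the norm of $x$
is $x^2=(x,x)$, and a root is a vector of norm $2$.

The primitive middle homology of $X$, with the sign of the form changed in case
(Q), is
\[
\La=U^{\oplus2}\oplus E_8^{\oplus2}\oplus L,
\]
where $U$ is the hyperbolic plane. The period domain $D$ is a component of
$\{[z]\in\P(\La\otimes\C)\mid z^2=0,\ (z,\bar z)<0\}$. Let $\Gamma$ be the
group of isometries of $\La$ that preserve $D$ and act trivially on
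$\La^*/\La$. With $\Omega$ the standard form on $\P^{2k+1}$, the period vector
is
\[
\omega(F)=\mathrm{Res}\,(\Omega/F^k)\in\La\otimes\C .
\]

\begin{proposition}[\cite{Be,LO,V,La,Lo}]\label{torelli}
The monodromy group is $\Gamma$. A meridian acts as the reflection $s_\delta$
in a root $\delta$, and every root occurs. The period map is an isomorphism
from the moduli space of hypersurfaces with at most simple singularities onto
the quotient by $\Gamma$ of
\[
D-\bigcup_{v\in\La^*,\ 0<v^2\le1}v^\perp .
\]
The smooth hypersurfaces correspond to the complement $D^\circ$ of the root
hyperplanes in this set. The map $\omega$ is a submersion from the universal
cover of $\cU$ onto the cone over $D^\circ$.
\end{proposition}

\subsection{Topological cycles of the cyclic covers}
The variety $Y$ is defined by $G=F+y^\ell=0$, where $y$ has weight $d/\ell$.
Let $E$ be the intersection form on $H=H_{2k+1}(Y,\Z)\simeq\Z^{2g}$. We have
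$1+\rho+\dots+\rho^{\ell-1}=0$ on $H$. Put
\[
\vp=1-\rho,\qquad\bar\vp=1-\rho^{-1},\qquad\text{so that}\quad\vp\bar\vp=m.
\]

Suppose that $X$ acquires a node with vanishing cycle $\delta$, and let
$\gamma$ be the monodromy on $H$. In case (Q), $Y$ acquires a node, and
$\gamma$ is the transvection along its vanishing cycle $\varepsilon$. In case
(C), $Y$ acquires an $A_2$ singularity. Its vanishing lattice $H_\delta$ is
unimodular and free of rank one over $\Z[\rho]$. The map $\gamma$ is
$-\rho^{\pm1}$ on $H_\delta$ and the identity on $H_\delta^\perp$.

The $\F_\ell$-vector space $\Lb=\La/(\La\cap\ell\La^*)$ has dimension $20$,
respectively $21$. It carries the nondegenerate quadratic form $q(x)=x^2/2$.

\begin{lemma}\label{modl}
\begin{itemize}
\item[$(1)$] The group $\Gamma$ acts absolutely irreducibly on $\Lb$, and
transitively on its nonzero isotropic vectors.
\item[$(2)$] There is a monodromy equivariant isomorphism
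$\kappa:\Lb\to H/\vp H$. In case (Q) it identifies $(\ ,\ )$ with $E$ modulo
$2$. In case (C) it identifies $q$ with $\pm E(\lambda,\rho\lambda)$ modulo
$3$.
\end{itemize}
\end{lemma}
\pr (1) The roots generate $\La$ and form one orbit. A nonzero invariant
subspace is not orthogonal to all roots. Hence it contains one of them, and
then all of them. A nonzero isotropic vector lifts to some $x\in\La$ with
$(x,\La)=\Z$. By Eichler's criterion, $x$ is equivalent to
$e+(x^2/2)e'\equiv e$, where $e,e'$ is a standard basis of $U$.

(2) Since $H_{2k}(Y,\Z)\simeq\Z$, a cycle $x\in\La$ bounds a chain $c$ in $Y$.
The class of $c-\rho c$ in $H/\vp H$ depends only on $x$. This defines an
equivariant map $\La/\ell\La\to H/\vp H$.

This map is nonzero. In case (Q) it is the transfer
$H_3(\P^3,X;\F_2)\to H_3(Y;\F_2)$, which is onto by the Smith sequence because
$H_3(X)=H_3(\P^3)=0$. In case (C) the Milnor fibre of the $A_2$ singularity is
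homotopic to the join of $\delta$ with three points. Hence $\delta$ is sent to
a generator of the direct summand $H_\delta$.

Thus the kernel contains no root. As in (1), it lies in the radical of
$\La/\ell\La$, which has dimension one. Counting dimensions gives the
isomorphism. By (1), an invariant bilinear form on $\Lb$ is unique up to a
scalar, which gives the remaining assertions. \qed

In case (Q), equivariance shows that $\varepsilon\equiv\kappa(\delta)$. So
$\varepsilon$ is an odd multiple of a primitive vector.

\subsection{Period integrals of the cyclic covers}\label{periods}
Let $J$ be the Jacobian ideal of $F$, and put $B=S/J$. The space $H^{k+1,k}(Y)$
consists of the classes $\eta_a=\mathrm{Res}\,(a\Omega'/G^{k+1})$. Here
$\Omega'$ is the standard form in $(x,y)$, and $a$ is an element of degree $2$
of the Jacobian ring of $G$. Hence the intermediate Jacobian is $T/H$, where
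\[
\text{(Q)}\quad T^*=S_2,\qquad\qquad\text{(C)}\quad T^*=yB_1\oplus B_2 .
\]
In case (C) the summands are the eigenspaces of $\rho$, of dimensions $6$ and
$15$.

In case (Q), let $a_1,\dots,a_g$ be the monomials of $S_2$. In case (C), choose
$a_1,\dots,a_g$ so that, together with the seven partial derivatives of $G$,
they have determinant $1$ with respect to the monomial basis of the quadrics in
$(x,y)$. For a symplectic basis $\alpha_i,\beta_i$ of $H$, put
\[
\Pi=\Big(\int_{\alpha_j}\eta_{a_i}\Big)_{i,j},
\]
and let $\tau$ be the normalized period matrix. The function $\det\Pi$ does not
depend on the choice of the $a_i$, and it is invariant under $SL_{2k+2}(\C)$.
Its degree of homogeneity in $F$ is
\begin{equation}\label{degree}
\text{(Q)}\quad-15,\qquad\qquad\text{(C)}\quad-60 .
\end{equation}
Indeed, replacing $G$ by $\lambda G$ multiplies $\det\Pi$ by $\lambda^{-20}$,
respectively $\lambda^{-63-7}$. The substitution $y\mapsto\lambda^{-1/\ell}y$
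multiplies it by $\lambda^{10/2}$, respectively $\lambda^{(21+8+1)/3}$. In the
last exponent the three terms come from $\Omega'$, from the monomial basis, and
from $\partial_yG$.

Let $K\subset\Sym^2T$ be the image of $d\tau$. By \cite{CG}, the derivative of
$\tau$ along $F'\in S_d$ is a fixed nonzero multiple of the form
$(a,a')\mapsto F'aa'$, with values in the socle of the Jacobian ring of $G$. In
case (Q) one may apply this result to the double cover $F+y^4=0$ of $Y$.
Macaulay duality gives
\begin{equation}\label{ivhs}
\begin{aligned}
\text{(Q)}\quad&K=J_4^\perp\subset S_4^*\subset\Sym^2T,\\
\text{(C)}\quad&K=\ker(B_1\otimes B_2\to B_3)^\perp\subset
B_1^*\otimes B_2^*=(\Sym^2T)^\rho .
\end{aligned}
\end{equation}

\subsection{Periods near the discriminant}
Let $t$ be a local equation of the discriminant at a general point. In case
(Q), we choose the symplectic basis near this point so that
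$\varepsilon\in\Z\alpha_1$. Then $\tau$ is holomorphic at $t=0$, except for a
term $(n^2/2\pi i)\log t$ in $\tau_{11}$ with $n$ odd. In case (C) the
monodromy has order $6$, so $\tau$ is a holomorphic function of $t^{1/6}$ with
values in the Siegel space.

\begin{lemma}\label{node}
\begin{itemize}
\item[$(1)$] The vector $\omega$ is holomorphic in $t^{1/2}$ and nonzero at
$t=0$. The function $(\delta,\omega)/t^{1/2}$ is a unit.
\item[$(2)$] In case (Q), $\Pi$ and $\Pi^{-1}$ are holomorphic at $t=0$. In
case (C), we have $(\det\Pi)^{-1}=O(|t|^{1/6})$.
\end{itemize}
\end{lemma}
\pr A cycle orthogonal to the vanishing cycles can be moved off the Milnor
ball, so its periods are holomorphic in $t$. This applies to the component
$\omega'$ of $\omega$ in $\delta^\perp$, and in case (Q) to $\Pi$. In Morse
coordinates one finds that $(\delta,\omega)$ is a unit times
$t^{(2k+1)/2-k}$. Since $\omega^2=0$, the function $\omega'^2$ has a simple
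zero at $t=0$. Hence $\omega'$ does not vanish there, and (1) follows.

For (2), restrict the family to a general rational curve of degree $\ell$ in
$\P(S_d)$, and let $s$ be the number of singular fibres. Extend the Hodge
bundle $H^{k+1,k}$ to a bundle $\cE$ on $\P^1$ by allowing sections whose Hodge
norm is $O(|t|^{-a})$ for some $a<1$. The sections of $\cE\otimes\Omega^1$ are
square integrable. By Zucker's theorem \cite{Z}, they inject into the part of
type $(k+2,k)$ of $H^1(\P^1,j_*H_\C)$. Since $\gamma-1$ has rank at most $2$,
this cohomology group has dimension at most $2s$. By Riemann--Roch,
\[
\deg\cE-g\le h^0(\cE\otimes\Omega^1)\le s .
\]
Let $b\in\Z$ be the order at $t=0$ of $\eta_{a_1}\wedge\dots\wedge\eta_{a_g}$
as a section of $\det\cE$. By (\ref{degree}), $\deg\cE$ is $30+bs$,
respectively $180+bs$. Therefore $b\le0$.

In case (Q) the normalized forms are a frame of $\cE$. So $b$ is the order of
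$\det\Pi$, and $b=0$. In case (C), $\gamma$ has exactly one eigenvalue other
than $1$ on the limit of $H^{3,2}$, and it is a primitive sixth root of unity.
Hence $\det\cE$ is generated by a section whose norm is comparable to
$|t|^{-a}$, with $a\in\{1/6,5/6\}$. So $|\det\Pi|$ is comparable to
$|t|^{b-a}$, and $b-a\le-1/6$. \qed

\section{Theta functions and Borcherds products}
\subsection{Theta constants at the fixed points}\label{theta}
Let $h$ be the positive hermitian form on $T$ with imaginary part $E$, the sign
of $E$ being chosen accordingly. For $a\in T$ put
\[
(U_af)(u)=\exp\big(-\pi h(u,a)-\tfrac\pi2h(a,a)\big)f(u+a).
\]
Then $U_aU_b=\ex[E(b,a)/2]\,U_{a+b}$. We define a monodromy invariant function
$\chi$ on $H$ by
\[
\text{(Q)}\quad\chi(\lambda)=(-1)^{q(\kappa^{-1}\lambda)},\qquad\qquad
\text{(C)}\quad\chi(\lambda)=(-1)^{E(\lambda,\rho\lambda)} .
\]
It satisfies $\chi(\lambda+\mu)=\chi(\lambda)\chi(\mu)(-1)^{E(\lambda,\mu)}$.
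So there is an entire function $\theta\neq0$ on $T$, unique up to a scalar,
with $U_\lambda\theta=\chi(\lambda)\theta$ for $\lambda\in H$. We normalize it
to be the exponential of a quadratic form times Riemann's theta function
$\theta[c](u,\tau)$, where $c$ is the half-integral characteristic of $\chi$.
By the theta transformation formula, $\theta/(\det\Pi)^{1/2}$ is independent of
the symplectic basis up to an eighth root of unity. See
\cite[Chapters 3 and 8]{BL}.

For $p\in H\otimes\Q$ put
\[
\theta_p=U_p\theta,\qquad\vt(p)=\theta_p(0).
\]
Thus $\vt(p)$ is a root of unity times the classical theta constant
$\theta[c+p](0,\tau)$. We have
\begin{equation}\label{rule}
\theta_{p+\lambda}=\chi(\lambda)\,\ex[E(p,\lambda)/2]\,\theta_p
\qquad(\lambda\in H).
\end{equation}
Put $P=\vp^{-1}H$, so that $P/H$ is the set of fixed points of $\rho$. For
$p\in P$ write $\bar p=\kappa^{-1}(\vp p)\in\Lb$. We call $p$
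\emph{admissible} if $\bar p\ne0$ and $q(\bar p)=0$.

\begin{lemma}\label{order}
Let $p\in P$. Near a general point of the discriminant, $\vt(p)$ is bounded. If
$(\bar p,\delta)=0$, then $\vt(p)^m=O(|t|^{1/2})$. In case (Q) we also have
$\theta[c](u,\tau)=O(|t|^{1/8})$ for bounded $u$.
\end{lemma}
\pr Boundedness follows from the behaviour of $\tau$. The condition
$(\bar p,\delta)=0$ means that $\gamma p\equiv p$ modulo $H$.

In case (Q), $\gamma$ then fixes the characteristic $c+p$. The first upper
entry of this characteristic is therefore $1/2$, and the theta series is
$O(|t|^{1/8})$. This includes $p=0$.

In case (C), $\gamma-1$ is invertible on $H_\delta$, so the component of $p$ in
$H_\delta\otimes\Q$ lies in $H_\delta$. At $t=0$, $\gamma$ is an automorphism
of the abelian variety, which therefore splits off an elliptic curve with
lattice $H_\delta$. The theta function of this curve is odd, because $\chi=-1$
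on the nonzero classes of $H_\delta/2H_\delta$. Hence $\vt(p)$ vanishes at
$t=0$, and $\vt(p)=O(|t|^{1/6})$. \qed

\subsection{The theta function at the origin}
In case (Q), $T=S_2^*$ is the space of symmetric $4\times4$ matrices, and $q$
is a split form. Hence $\theta$ is even.

\begin{proposition}\label{cone}
In case (Q) there is a constant $c_0\neq0$ such that, for every $F\in\cU$ and
up to an eighth root of unity,
\[
\theta(u)=c_0\,(\det\Pi)^{1/2}\Delta(F)^{1/8}\det(u)+O(|u|^6).
\]
\end{proposition}
\pr We first show that for general $F$ the ideal generated by $K$ in $\Sym\,T$
contains $\Sym^6T$. The space $J_4$ has dimension $16$ for nodal quartics as
well, since a K3 surface has no vector fields. By semicontinuity it suffices to
prove the assertion for $J_4^\perp$ when $F$ is a general Kummer quartic.

Evaluation at a node is a vector $n\in T$ with $n^2\in J_4^\perp$. The sixteen
nodes are a general orbit of the Heisenberg group, which acts on $S_2$ through
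the ten even characters of $(\Z/2)^4$. So the linear relations among the
sixteen vectors $n$ are spanned by the six odd characters. These are the
nonzero elements of two complementary subgroups of order $4$. Hence the nodes
can be arranged in a $4\times4$ array so that the relations are
\[
\sum_{i,j}(a_i+b_j)\,n_{ij}=0,\qquad\sum a_i=\sum b_j=0 .
\]
For $a=(5,1,-3,-3)$ and $b=(3,-1,-1,-1)$ exactly five coefficients vanish, and
their vanishing determines $(a,b)$ up to a scalar. After scaling, the other
eleven vectors are therefore a basis $n_1,\dots,n_{10}$ of $T$ together with
its sum. In $\C[n_1,\dots,n_{10}]/(n_1^2,\dots,n_{10}^2)$, multiplication by
$(\sum n_i)^2$ maps degree $4$ onto degree $6$, by the hard Lefschetz theorem
for $(\P^1)^{10}$. This proves the assertion.

Let $\mu$ be the multiplicity of $\theta$ at $0$ for general $F$, and let
$\sigma(F;u)$ be the term of degree $\mu$ of $\theta/(\det\Pi)^{1/2}$. The
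derivatives of $\theta[c](u,\tau(F))$ with respect to $F$ have multiplicity at
least $\mu$. By the heat equation, $\sigma$ is annihilated by $K$, regarded as
a space of differential operators. Hence $\mu\le5$, and $\mu\le4$ by parity.

The function $\sigma^8/\Delta$ is single valued on $\cU$. By Lemmas \ref{node}
and \ref{order} it is holomorphic on $S_d$. The matrix $\Pi$ has degree $-3/2$
in $F$, so $\sigma^8/\Delta$ has degree $60+12\mu-108=12(\mu-4)$ in $F$. Thus
$\mu=4$ and $\sigma^8/\Delta$ does not depend on $F$. It is then a nonzero
$SL_4$-invariant polynomial of degree $32$ in $u$, hence a multiple of
$\det(u)^8$. \qed

\begin{lemma}\label{nonzero}
For $p\in P$, the function $\vt(p)$ of $F$ is not identically zero if and only
if $p$ is admissible.
\end{lemma}
\pr We have $\theta\circ\rho=\zeta\theta$ with $\zeta^\ell=1$. Since
$\rho p=p-\vp p$, rule (\ref{rule}) gives
$\vt(\rho p)=\ex[\pm q(\bar p)/\ell]\,\vt(p)$.

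In case (Q) we know that $\zeta=1$ and $\vt(0)=0$. In case (C) the holomorphic
Lefschetz formula gives
\[
\zeta^{\pm1}=\frac{\sum_{x\in\Lb}\ex[\pm q(x)/3]}
{(1-\ex[1/3])^{6}(1-\ex[-1/3])^{15}} .
\]
Both numerator and denominator are $\pm(\sqrt{-3})^{21}$, so $\zeta=1$.
Moreover $\theta$ is odd in this case. Indeed, $H/2H$ is a hermitian space of
dimension $21$ over $\F_4$, so the sum of $\chi$ over it is $(-2)^{21}<0$.

Thus $\vt(p)=0$ in both cases unless $p$ is admissible. The $\theta_p$ with
$p\in P/H$ are a basis of the sections of a polarization of type $(m,\dots,m)$
on $T/\vp H$, so they have no common zero. We conclude by Lemma
\ref{modl}~(1). \qed

\subsection{Borcherds products}\label{products}
For an admissible $p$, put $M=M_p=\{x\in\La\mid(x,\bar p)=0\text{ in }\F_\ell\}$.
By Lemma \ref{modl},
\[
M\simeq U\oplus U(\ell)\oplus E_8^{\oplus2}\oplus L .
\]
We describe $M^*/M$, with norms taken modulo $2$.

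In case (Q), let $e,e',a$ be the standard generators coming from $U(2)$ and
$\langle4\rangle$. The generators $e+2a$, $e'+2a$ and $a+e+e'$ give an
orthogonal decomposition $(\Z/2)^2\oplus\Z/4$. The three nonzero elements $s$
of the first summand have norm $1$, and the generator of the second has norm
$5/4$. In case (C), $M^*/M$ is an orthogonal sum $(\Z/3)^3$ whose generators
have norm $4/3$.

In both cases this is the negative of the discriminant form of $R$, and all its
automorphisms are induced by isometries of $R$. Gluing therefore realizes $M$
as the orthogonal complement of $R$ in the even unimodular lattice $II_{26,2}$,
uniquely up to isometry. Let $\Phi_{12}$ be Borcherds' form of weight $12$ for
$II_{26,2}$, whose divisor is the sum of the root hyperplanes \cite{Bo1}.
Following \cite{BKPS}, we set
\[
\Psi_p(z)=\frac{\Phi_{12}(Z)}{\prod_{r}(r,Z)}\bigg|_{Z=z\in M\otimes\C},
\]
where $r$ runs over the positive roots of $R$. This is a holomorphic modular
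form on the cone over $D$, determined by $\bar p$ up to sign. Its weight, that
is, minus its degree of homogeneity, is $12+18=30$ in case (Q) and $12+9=21$ in
case (C).

\begin{remark}
Write $M=U\oplus M'$, and let $w\in M'\otimes\C$ be the tube domain coordinate.
By \cite[Theorem 13.3]{Bo2}, near the cusp $\Psi_p$ is a constant multiple of
\[
\ex[(\varrho,w)]\prod_{v\in M'^*,\ v>0}\big(1-\ex[(v,w)]\big)^{c(v)} .
\]
Here $\varrho$ is the Weyl vector of a chamber. The exponent $c(v)$ is the
coefficient of $x^{1-v^2/2}$ in $\prod_{n\ge1}(1-x^n)^{-24}\sum_rx^{r^2/2}$,
where $r$ runs over the coset of $R$ glued to $v$.
\end{remark}

We call a vector $v\in M^*$, and its hyperplane, \emph{short} if $0<v^2<2$. The
short vectors lie in the following classes.
\[
\begin{array}{c|c|l}
 &v^2&\text{classes in }M^*/M\\ \hline
\text{(Q)}&5/4&(0,\pm1)\\
 &1&(0,2)\text{ and the three classes }(s,0)\\
 &1/4&\text{the six classes }(s,\pm1)\\ \hline
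\text{(C)}&4/3&\text{the six classes with one nonzero coordinate}\\
 &2/3&\text{the twelve classes with two nonzero coordinates}
\end{array}
\]
Since $\La^*\subset M^*$, the hyperplanes removed from $D$ in Proposition
\ref{torelli} are short. No root hyperplane is short, because $2/v^2$ is never
a rational square in this table.

\begin{lemma}\label{divisor}
Apart from short hyperplanes, the divisor of $\Psi_p$ consists of the
hyperplanes $\delta^\perp$ for the roots $\delta$ with $(\bar p,\delta)=0$,
each with multiplicity one. In case (C), its multiplicity along $v^\perp$ is
$3$ if $v^2=4/3$.
\end{lemma}
\pr The multiplicity is the number of pairs $\pm(v+r)$ of roots of $II_{26,2}$,
with $r\in R^*$ and $v\in M^*$, such that $v$ defines the given hyperplane.
Either $r=0$ and $v$ is a root of $M$, or $v$ is short. If $v^2=4/3$, then $r$
is one of the three minimal vectors in a nonzero class of $A_2^*/A_2$. \qed

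\section{Thomae type formulas}
\subsection{Main Theorem}
Put $\nu=0$ in case (Q) and $\nu=1/4$ in case (C).

\begin{theorem}\label{main}
There is a constant $c_1\neq0$, depending only on the case, such that
\[
\vt(p)^m=c_1\,(\det\Pi)^{m/2}\,\Delta(F)^{\nu}\,\Psi_p(\omega(F))
\]
up to a root of unity, for every $F\in\cU$, every symplectic basis of $H$ and
every admissible $p$.
\end{theorem}

The proof occupies this section. Fix an admissible $p$ and put
\[
f=\frac{\vt(p)^m}{(\det\Pi)^{m/2}\,\Delta^\nu\,\Psi_p(\omega)} .
\]
By Lemma \ref{nonzero}, $f\ne0$. The monodromy is transitive on the admissible
classes, so it suffices to show that $f$ is constant.

\begin{lemma}\label{descent}
A power of $f$ is a meromorphic function on $D$, invariant under a subgroup of
finite index of $\Gamma$. Its poles lie on short hyperplanes.
\end{lemma}
\pr Let $\Gamma'$ be the kernel of the action of $\Gamma$ on $\Lb$, and let
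$\cU'\to\cU$ be the corresponding finite cover. Suitable powers of
$\vt(p)/(\det\Pi)^{1/2}$ and of $\Psi_p(\omega)$ are holomorphic on $\cU'$.
They are homogeneous, and they are bounded at the general points of the
discriminant by Lemmas \ref{node} and \ref{order}. Hence they are algebraic,
and a power of $f$ is a rational function on $\cU'$.

This function is invariant under $SL_{2k+2}(\C)$. By (\ref{degree}) the
denominator of $f$ has degree
\[
\text{(Q)}\quad-30+30=0,\qquad\qquad\text{(C)}\quad-90+48+42=0 .
\]
So the function is constant on the orbits of $GL_{2k+2}(\C)$. Since
$-1\notin\Gamma$, the action of $\Gamma$ on $D$ is generically free. By
Proposition \ref{torelli}, the general fibres of $\cU'\to\Gamma'\backslash D$
are then orbits. Thus the function descends to a rational function on
$\Gamma'\backslash D$.

By Lemma \ref{divisor}, its poles lie on short hyperplanes and root
hyperplanes. Consider a general point of the discriminant, with vanishing cycle
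$\delta$. By Lemma \ref{node}, $(\det\Pi)^{-m/2}\Delta^{-\nu}$ is bounded
there. The function $\Psi_p(\omega)$ is a unit if $(\bar p,\delta)\neq0$, and a
unit times $t^{1/2}$ otherwise. By Lemma \ref{order}, $f$ is bounded. So there
is no pole along $\delta^\perp$. \qed

In what follows, orders and weights attached to $f$ are those attached to this
power, divided by the exponent. By the Koecher principle it remains to show
that $f$ has no poles.

\subsection{An inequality for polar divisors}
Let $N$ be an even lattice of signature $(n,2)$. For a class $\xi\in N^*/N$ and
$a>0$, put $Z(\xi,a)=\frac12\sum x^\perp$, where $x$ runs over the vectors of
norm $a$ in $\xi$. We shall need the following three situations.
\[
\begin{array}{c|ccc}
n&19&18&17\\ \hline
|N^*/N|\text{ at most}&36&48&64\\
C_n&214&267&325
\end{array}
\]

\begin{lemma}\label{mass}
In these situations, let $\varphi\neq0$ be a meromorphic modular form of weight
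$-w$ for a subgroup of finite index of $O(N)$. Suppose that
$\mathrm{div}\,\varphi+\sum b_iZ(\xi_i,a_i)\ge0$, where $b_i\ge0$. Then
\[
w\le\frac{C_n}{2\sqrt{|N^*/N|}}\sum_ib_i\Big(\frac{a_i}2\Big)^{n/2}.
\]
\end{lemma}
\pr Define the degree of a divisor as its volume divided by the volume of the
modular variety. The divisor of a meromorphic modular form has degree equal to
its weight \cite[Theorem 1]{Br}. Put $\varkappa=1+n/2$, and consider the
Eisenstein series of weight $\varkappa$ for the Weil representation of $N$,
with constant term $1$ at the class $0$. By \cite{BK,Ku}, the degree of
$Z(\xi,a)$ is $|e|/2$, where $e$ is the coefficient of index $(\xi,a/2)$ of
this series.

The usual Fourier expansion gives
\[
|e|\le\frac{(2\pi)^\varkappa}{\Gamma(\varkappa)}\Big(\frac a2\Big)^{n/2}
\sum_{c\ge1}c^{-\varkappa}\sum_{d\in(\Z/c)^\times}|W_{c,d}| .
\]
Here $W_{c,d}$ is a matrix entry of the Weil representation at an element with
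bottom row $(c,d)$. We have $|W_{1,0}|=|N^*/N|^{-1/2}$, and $|W_{c,d}|\le1$ by
unitarity. For $n=19,18,17$, the number $(2\pi)^\varkappa/\Gamma(\varkappa)$ is
less than $212.2$, $264.3$, $320.8$. The sum $\sum_{c\ge2}(c-1)c^{-\varkappa}$
is less than $0.0008$, $0.0011$, $0.0015$. These bounds give the constants
$C_n$. \qed

We apply the lemma as follows. Let $v_1,\dots,v_j$ be a basis of a primitive
positive definite sublattice of $M^*$, and let $N$ be its orthogonal complement
in $M$. Then $N^*$ is the orthogonal projection of $M^*$, and
\[
|N^*/N|=|M^*/M|\cdot\det\big((v_i,v_{i'})\big).
\]
The \emph{pattern} of a short vector $v'$ consists of its class in $M^*/M$ and
the numbers $(v',v_i)$. These numbers are determined modulo $\Z$ by the class.
The vectors of one pattern project injectively to vectors of one norm $a$ in
one class $\xi\in N^*/N$. If the projection is nonzero, then $v'^\perp$ meets
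the domain of $N$ only when $a>0$. So poles of order at most $b$ along these
hyperplanes contribute at most $bZ(\xi,a)$ to the polar divisor of a
restriction to this domain.

Take $j=1$, and suppose that $f$ has a pole of order $w>0$ along $v^\perp$,
where $v$ is primitive. Then the restriction of $f\cdot(v,z)^w$ to $v^\perp$ is
nonzero and has weight $-w$. The norms of the projections are
$a=v'^2-(v',v)^2/v^2$.

\subsection{Quartic surfaces}
Let $v$ be a primitive short vector. We have $n=18$ and $|N^*/N|=16v^2$. For
each norm of $v'$, we sum $(a/2)^9$ over all patterns with $a>0$ and multiply
by $267/(8\sqrt{v^2})$. The table lists the sums, each followed by an upper
bound for the product.
\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|lc|lc}
\text{class of }v&v'^2=5/4&&v'^2=1&\\ \hline
(0,\pm1)&2(\frac35)^9+2(\frac25)^9&0.62&
3(\frac12)^9+2(\frac25)^9+6(\frac1{10})^9&0.20\\
(s,0)&2(\frac58)^9+4(\frac18)^9&0.98&2(\frac12)^9+4(\frac38)^9&0.16\\
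(0,2)&4(\frac12)^9&0.27&4(\frac12)^9&0.27\\
(s,\pm1)&\le4(\frac58)^9&3.9&\le8(\frac12)^9&1.1
\end{array}
\]
For instance, if $v$ and $v'$ both lie in the class $(0,1)$, then $(v,v')$ is
$1/4$ or $-3/4$, and $a$ is $6/5$ or $4/5$. For $v'^2=1/4$ the sum is at most
$12(1/8)^9$ in every row, and the product is less than $10^{-5}$.

Let $b\ge0$ be the least number such that the pole orders of $f$ are at most
$b$, $1.2b$ and $10b$ along the hyperplanes of primitive vectors of norm $5/4$,
$1$ and $1/4$ respectively. Suppose that $b>0$, and choose $v$ for which
equality holds. According to the row of $v$, Lemma \ref{mass} gives one of the
inequalities
\begin{align*}
1&\le0.62+1.2\cdot0.20+10^{-4},&1.2&\le0.98+1.2\cdot0.16+10^{-4},\\
1.2&\le0.27+1.2\cdot0.27+10^{-4},&10&\le3.9+1.2\cdot1.1+10^{-4}.
\end{align*}
All four are false. Hence $b=0$, which proves Theorem \ref{main} in case (Q).

\subsection{Cubic fourfolds}
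Here one restriction is not enough, and we use the fact that $f$ is locally a
cube. All short vectors are primitive. Let $b\ge0$ and $b'\ge0$ be the largest
pole orders of $f$ along hyperplanes of norm $4/3$ and $2/3$ respectively. The
former hyperplanes meet $D^\circ$, so $b\le3$ by Lemma \ref{divisor}.

If $b'>0$, restrict to a hyperplane $v^\perp$ with $v^2=2/3$ on which the order
$b'$ is attained. We have $n=19$ and $|N^*/N|=18$. A class of norm $4/3$
contributes $(2/3)^{9.5}$ or the smaller number $(7/12)^{9.5}+(1/3)^{9.5}$. A
class of norm $2/3$ contributes at most $2(1/3)^{9.5}$. Lemma \ref{mass} gives
\begin{equation}\label{bb}
b'\le3.22\,b+0.02\,b'.
\end{equation}
In particular $b'<10$, and it suffices to prove that $b=0$.

Call $(v_1,\dots,v_j)$ \emph{good} if the $v_i$ are mutually orthogonal vectors
of norm $4/3$ that span a primitive sublattice of $M^*$. Their classes are then
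distinct up to sign, so $j\le3$. Put $Z=v_1^\perp\cap\dots\cap v_j^\perp$. The
lattice $\bigoplus\Z v_i$ has no vectors of norm $2/3$ or $2$, and its vectors
of norm $4/3$ are the $\pm v_i$. So a general point of $Z$ lies in $D^\circ$,
and lies on no short hyperplane other than the $v_i^\perp$. By Lemma
\ref{divisor}, near such a point we have
\begin{equation}\label{cube}
f=\varphi^3\Big/\prod_i(v_i,z)^3,\qquad\varphi\text{ holomorphic}.
\end{equation}
Hence the restriction $f_Z$ of $f\prod(v_i,z)^3$ to $Z$ is defined. It has
weight $-3j$.

Suppose that $b>0$. Then $f_Z\ne0$ for some good tuple with $j=1$. Choose a
good tuple with $f_Z\neq0$ and $j$ maximal. We have $n=20-j$ and
$|N^*/N|=27(4/3)^j$. If $(v_1,\dots,v_j,v')$ is good, then the function
$\varphi$ in (\ref{cube}) for this longer tuple vanishes on $Z\cap v'^\perp$,
by maximality. So $f_Z$ has no pole there. The remaining short vectors
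$v'\ne\pm v_i$ whose hyperplanes meet $Z$ are of four kinds.
\begin{itemize}
\item[(a)] $v'\equiv\pm v_i$ modulo $M$ for some $i$. Then $\pm(v',v_i)$ is
$1/3$ or $-2/3$. The other products $(v',v_{i'})$ vanish, except possibly one
that equals $\pm1$. For each of the $2j$ classes, the sum of $(a/2)^{n/2}$ is
\[
(5/8)^{n/2}+(1/2)^{n/2}+2(j-1)\big((1/4)^{n/2}+(1/8)^{n/2}\big).
\]
\item[(b)] $v'^2=4/3$, $v'$ lies in another class, and it is not orthogonal to
all the $v_i$. Exactly one product is $\pm1$, and $a=7/12$. There are
$4j(3-j)\le8$ patterns.
\item[(c)] $v'^2=4/3$ and $v'$ is orthogonal to all the $v_i$, but the extended
tuple is not good. Then $j\le2$ and $v'$ is not primitive in $N^*$. Since the
norms of $N^*$ lie in $\frac1{12}\Z$, we have $v'/2\in N^*$. So these
hyperplanes are contained in $\sum_\xi Z(\xi,1/3)$.
\item[(d)] $v'^2=2/3$. Then $|(v',v_i)|<1$, so each of the twelve classes has
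at most four patterns. We have $a\le2/3$.
\end{itemize}
The pole order of $f$ is at most $3$ in (a), (b) and (c), and at most $10$ in
(d). Thus the last three kinds contribute at most
$(24+480)\,3^{-n/2}+3\cdot48\cdot6^{-n/2}$ to the sum in Lemma \ref{mass}. We
obtain the following upper bounds for the right hand side of that lemma.
\[
\begin{array}{c|cc|c}
j&\text{(a)}&\text{(b), (c), (d)}&\text{total}\\ \hline
1&1.38&0.27&1.65\\
2&3.82&0.50&4.32\\
3&7.76&0.91&8.67
\end{array}
\]
Each total is less than $3j$, which contradicts the lemma. Hence $b=0$, and
$b'=0$ by (\ref{bb}). This completes the proof of Theorem \ref{main}. \qed

\section{The inverses of the period maps}\label{inverse}
\subsection{Roots of the Borcherds products}
Fix a reference point of $\cU$. Near it put
\[
\psi_p=\frac{\vt(p)}{c_1^{1/m}(\det\Pi)^{1/2}\Delta^{\nu/m}}\qquad(p\in P).
\]
By Theorem \ref{main}, $\psi_p$ is a function of $z=\omega(F)$. It is a branch
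of $\Psi_p(z)^{1/m}$ times a root of unity if $p$ is admissible, and it is zero
otherwise. Paths in $D^\circ$ lift to the universal cover of $\cU$ by
Proposition \ref{torelli}. So the vector $\psi=(\psi_p)$ continues
holomorphically along every such path, and it remains proportional to
$(\vt(p))$. The following rules fix the roots of unity.

\begin{proposition}\label{roots}
\begin{itemize}
\item[$(1)$] We have $\psi_{p+\lambda}=\chi(\lambda)\ex[E(p,\lambda)/2]\psi_p$
for $\lambda\in H$.
\item[$(2)$] Let a meridian act as $s_\delta$ on $\La$ and as $\gamma$ on $H$.
Continuation along the corresponding path from $z$ to $s_\delta z$ gives
\[
\psi_p(s_\delta z)=\ex\big[\tfrac1{2m}\big]\,\psi_{\gamma p}(z).
\]
\end{itemize}
These rules determine the vector $\psi$ from any one of its nonzero entries.
\end{proposition}
\pr Part (1) is (\ref{rule}). By the transformation formula for
$\theta/(\det\Pi)^{1/2}$, part (2) holds with some constant factor independent
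of $p$. To find this factor, take an admissible $p$ with $(\bar p,\delta)=0$.
We can arrange that $\gamma p=p$ by subtracting an integral multiple of
$\beta_1$ in case (Q), or an element of $H_\delta$ in case (C). By Lemmas
\ref{node} and \ref{divisor}, $\psi_p/t^{1/(2m)}$ has a nonzero limit as
$t\to0$. This gives the factor. The last assertion follows from Lemma
\ref{modl}~(1). \qed

Thus the projective point $[\psi(z)]$ is given by the $m$-th root of a single
Borcherds product and its translates. The only other data are $H$, $E$, $\rho$,
$\kappa$ and a set of generating meridians with their Picard--Lefschetz
transformations. They are topological, and are fixed once for all.

\subsection{Equations of the intermediate Jacobian}
Consider $\P^{m^g-1}$ with coordinates $\xi_p$ $(p\in P)$ subject to the rule
(\ref{rule}). The functions $\theta_p$ embed $A=T/\vp H$ in this space, and the
origin goes to $[\psi(z)]$. The map $\vp$ identifies $T/H$ with $A$, and the
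$m$-th power of the theta bundle with the hyperplane bundle. The automorphism
$\rho$ acts by $\xi_p\mapsto\xi_{\rho^{\pm1}p}$. We use two standard facts.
The embedding is projectively normal \cite[Theorem 7.3.1]{BL}. Its ideal is
generated in degree $2$ if $m=4$, and in degrees at most $3$ if $m=3$
\cite[Theorem 7.4.1]{BL}.

\begin{proposition}\label{eqQ}
In case (Q), $A$ is defined by the quadrics that vanish at the points
\[
\big(\ex[E(p,a)/2]\,\psi_{p+a}(z)\big)_p,\qquad a\in P/2H .
\]
\end{proposition}
\pr These points are the images of $P$. We must show that a section of
$\mathcal O_A(2)$ vanishing on $P$ is zero. The group $H/2H$ acts on
$H^0(\mathcal O_A(2))$, and its eigenspaces are the spaces of sections of
translates of the squared theta bundle on $T/H$. They are irreducible and
pairwise inequivalent under the group generated by the translation operators of
$P$. The sections vanishing on $P$ form an invariant subspace, hence a sum of
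eigenspaces. But each eigenspace is base point free. \qed

In case (C), for $a=(a_0,a_1,a_2)\in P^3$ put
\begin{gather*}
b_i=\vp^{-1}(a_0+\rho^ia_1+\rho^{2i}a_2)\in\tfrac13H\qquad(i=0,1,2),\\
C_a=\sum_{p\in P/H}\chi(\vp p)\,\ex[E(p,a_0+a_1+a_2)/2]\;
\xi_{p+a_0}\xi_{p+a_1}\xi_{p+a_2}.
\end{gather*}
Let $r$ run over representatives of $\frac13H/H$, and let $W_r$ be the span of
the cubics $C_a$ with $b_0=r$. Define a linear form $\lambda_r$ on $W_r$ as
follows.
\begin{itemize}
\item If $r\in P$, then $b_1,b_2\in P$, and we put
$\lambda_r(C_a)=\psi_{b_1}(z)\psi_{b_2}(z)$.
\item If $r\notin P$, we put $\lambda_r(C)=C(\psi(z))$. If this form is zero at
the given point $z$, we take instead one of its nonzero Taylor coefficients of
lowest order at $z$.
\end{itemize}

\begin{proposition}\label{eqC}
In case (C), the forms $\lambda_r$ are well defined up to scalars, and $A$ is
defined by the cubics in their kernels.
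\end{proposition}
\pr The formula $a\mapsto b$ defines a unitary automorphism $\phi$ of $T^3$
that commutes with $\rho$. Put $\Theta(u)=\theta(u_0)\theta(u_1)\theta(u_2)$.
Then $\Theta\circ\phi$ is the theta function of the lattice $\phi^{-1}H^3$ with
semicharacter $(-1)^{E(\lambda,\rho\lambda)}$. The vectors $(p,p,p)$ with
$p\in P/H$ represent this lattice modulo its intersection with $H^3$. Averaging
over them gives
\[
\sum_{p\in P/H}\chi(\vp p)\,U_{(p,p,p)}\Theta=c_2\,\Theta\circ\phi .
\]
The summands are linearly independent, so $c_2\ne0$. Apply $U_a$ and restrict
to the diagonal. We obtain
\begin{equation}\label{cubicrel}
C_a\big((\theta_p(u))_p\big)=c_2\,\vt(b_1)\vt(b_2)\,\theta_{b_0}(\bar\vp u).
\end{equation}

Replacing $a_0$ by $a_0+\lambda$, with $\lambda\in H$, multiplies the $p$-th
term of $C_a$ by a constant times $\ex[E(p,\lambda)]$. Hence $W_r$ depends only
on $r$ modulo $H$. By Fourier inversion, the monomial
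$\xi_{a_0}\xi_{a_1}\xi_{a_2}$ lies in the sum of the $W_r$ with $r\in b_0+P$.
In particular the $W_r$ span all cubics. The functions $\theta_r(\bar\vp u)$
are a basis of $H^0(\mathcal O_A(3))$. By (\ref{cubicrel}), a cubic $C\in W_r$
restricts to $\lambda'_r(C)\theta_r(\bar\vp u)$ for a linear form $\lambda'_r$.
So the cubics containing $A$ are spanned by the kernels of the $\lambda'_r$. Up
to a nonzero scalar, $\lambda'_r$ depends holomorphically on $F$. It is never
zero, by projective normality.

For $r\in P$, formula (\ref{cubicrel}) shows that $\lambda_r$ is a nonzero
multiple of $\lambda'_r$. For $r\notin P$, the form $C\mapsto C(\psi(z))$ is a
nonzero multiple of $\vt(r)\lambda'_r$. It remains to prove that $\vt(r)$ is
not identically zero.

Put $s=\vp r\in P$, so that $\bar s\neq0$. Every nonzero vector of $\Lb$ is a
sum of two nonzero isotropic vectors, and hence of three. By Lemma
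\ref{nonzero}, the corresponding monomial is not identically zero at $\psi$. So
$\vt(r')\not\equiv0$ for some $r'\in r+P$. The square of a meridian acts as
$\rho^{\pm1}$ on $H_\delta$ and trivially on $H_\delta^\perp$. It therefore
translates $(r+P)/H$ by the element $\pm(\bar s,\delta)\delta$ of
$\Lb\simeq P/H$. These elements span a nonzero subspace stable under all
reflections, which is $\Lb$ by Lemma \ref{modl}. Thus the monodromy carries
$r'$ to $r$ modulo $H$, and $\vt(r)\not\equiv0$. \qed

\subsection{The equation of the hypersurface}
The equations of $A$ give its affine tangent space $\widehat T$ at $\psi(z)$
and the quotient $T=\widehat T/\C\psi(z)$. They also give the second
fundamental form
\[
\mathrm{II}:\Sym^2T\to\C^{m^g}/\widehat T .
\]

\begin{lemma}\label{second}
The map $\mathrm{II}$ is injective on $(\Sym^2T)^\rho$.
\end{lemma}
\pr In case (Q) this holds because the fourth power of an ample bundle is
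$2$-jet ample \cite{BS}.

In case (C), let $\mathrm{II}(Q)=0$. Then a differential operator with symbol
$Q$ annihilates $\theta(u+a)\theta(u+b)\theta(u-a-b)$ at $u=0$, for all $a$ and
$b$. Take $a$ with $\theta(a)=0$, and put $w=Q(d\theta(a),\cdot)\in T$. The
Leibniz rule shows that
\[
(\partial_w\log\theta)(b)+(\partial_w\log\theta)(-a-b)
\]
does not depend on $b$.

Write $T/H$ as a product of indecomposable principally polarized factors with
tangent spaces $T_i$. Let $\Theta_i$ be the corresponding components of the
theta divisor, and take $a$ general on $\Theta_i$. The second summand has no
pole along any $\Theta_j$, except when $j=i$ and $\dim T_i=1$. With this
exception, $w$ is tangent to $\Theta_j$, so its component in $T_j$ is zero. The
covectors $d\theta(a)$ span $T_i^*$. Hence $Q$ lies in the sum of the
$\Sym^2T_i$ over the elliptic factors. The map $\rho$ permutes the factors, and
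it preserves each one because $1+\rho+\rho^2=0$. It acts on each of these lines
$\Sym^2T_i$ by a primitive cube root of unity. So $Q=0$ if $Q$ is invariant.
\qed

\begin{theorem}\label{inv}
Let $z$ be any point of the cone over $D^\circ$, and let $\psi$ be any branch
at $z$ of the vector of roots of Borcherds products in Proposition \ref{roots}.
The following steps produce a smooth quartic surface, respectively a smooth
cubic fourfold, with period point $[z]$.
\begin{enumerate}
\item Form the equations of $A$ by Proposition \ref{eqQ} or \ref{eqC}, and
compute $T$ and $\mathrm{II}$ at $\psi(z)$.
\item Let $K$ be the space of those $Q\in(\Sym^2T)^\rho$ for which
$\mathrm{II}(Q)$ lies in the span of the first derivatives of $\psi$ at $z$.
\item[3Q.] In case (Q), the tangent cone of $A\cap\{\xi_0=0\}$ at the origin is
a quartic in $T$. Identify $T$ with $S_2^*$ so that this quartic becomes the
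determinant. Then $K\subset S_4^*$. Put $J_4=K^\perp\subset S_4$.
\item[3C.] In case (C), let $V$ and $V'$ be the eigenspaces of $\rho$ in $T^*$,
of dimensions $6$ and $15$. Up to a scalar there is exactly one nonzero linear
map $\beta:\Sym^2V\to V'$ such that
\[
x\otimes\beta(x'x'')-x'\otimes\beta(xx'')\in K^\perp\qquad(x,x',x''\in V).
\]
Identify $V$ with $S_1$, and put $J_3=V\cdot\ker\beta\subset S_3$.
\item[4.] Take any smooth solution $F'\in S_d$ of the linear system
\[
x_i\,\partial F'/\partial x_j\in J_d\qquad\text{for all }i,j.
\]
\end{enumerate}
\end{theorem}
\pr Let $F$ be a form with period vector $z$, marked in accordance with the
branch. By Theorem \ref{main} and Propositions \ref{eqQ} and \ref{eqC}, step 1
yields the intermediate Jacobian of its cyclic cover. By the heat equation, the
derivative of $\psi$ along a tangent vector $v$ is congruent modulo
$\widehat T$ to a fixed nonzero multiple of $\mathrm{II}(d\tau(v))$. By Lemma
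\ref{second}, step 2 yields the space $K$ of (\ref{ivhs}).

In case (Q), the tangent cone is the determinant by Proposition \ref{cone}. By
a theorem of Frobenius, every linear map of the space of symmetric matrices
that preserves this cone comes from $GL_4(\C)$. So step 3Q yields the degree
$4$ part of the Jacobian ideal of $F$, in some system of coordinates.

In case (C), the condition on $\beta$ says that
$x\,\beta(x'x'')=x'\beta(xx'')$ in $B_3$. The Koszul sequence
\[
B_{j-1}\to\mathrm{Hom}(B_1,B_j)\to\mathrm{Hom}(\wedge^2B_1,B_{j+1})
\]
is exact for $j=1,2$. Indeed, its cohomology is the part of degree $j+5$ of
$\mathrm{Tor}_5^S(\C,B)$. This group is concentrated in degree $10$, since $B$
is a complete intersection of six quadrics. Exactness for $j=2$ gives
$\beta(x'x'')=x'\iota(x'')$ for an endomorphism $\iota$ of $B_1$. Exactness for
$j=1$ shows that $\iota$ is a scalar. Hence $\beta$ is a multiple of the
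multiplication map, and step 3C yields the degree $3$ part of the Jacobian
ideal.

The last step is the argument of \cite[Proposition 1.1]{Do}. The solution space
contains $F$, and it lies in $J_d$ by Euler's identity. For a smooth solution
$F'$ the forms $x_i\partial_jF'$ are linearly independent, so they span $J_d$.
Thus the smooth solutions form a connected manifold that is everywhere tangent
to the orbits of $GL_{2k+2}(\C)$, and these orbits have constant dimension. All
smooth solutions therefore lie in the orbit of $F$. \qed

\begin{remark}
Apart from the normal form in step 3Q, every step consists of solving linear
equations. The vector $\psi$ has $2^{20}$, respectively $3^{21}$, entries, so
we make no claim of numerical efficiency.
\end{remark}

\begin{thebibliography}{CMW2}
\bibitem[ACT]{ACT} D. Allcock, J. Carlson and D. Toledo, The complex hyperbolic
geometry of the moduli space of cubic surfaces, \textsl{J. Algebraic Geom.}
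\textbf{11} (2002), 659--724.
\bibitem[BS]{BS} Th. Bauer and T. Szemberg, Higher order embeddings of abelian
varieties, \textsl{Math. Z.} \textbf{224} (1997), 449--455.
\bibitem[Be]{Be} A. Beauville, Le groupe de monodromie des familles
universelles d'hypersurfaces et d'intersections compl\`etes, Lecture Notes in
Math. 1194, Springer, 1986, 8--18.
\bibitem[BL]{BL} C. Birkenhake and H. Lange, \textsl{Complex Abelian
Varieties}, 2nd ed., Springer, 2004.
\bibitem[Bo1]{Bo1} R. Borcherds, Automorphic forms on $O_{s+2,2}(\mathbb R)$
and infinite products, \textsl{Invent. Math.} \textbf{120} (1995), 161--213.
\bibitem[Bo2]{Bo2} R. Borcherds, Automorphic forms with singularities on
Grassmannians, \textsl{Invent. Math.} \textbf{132} (1998), 491--562.
\bibitem[BKPS]{BKPS} R. Borcherds, L. Katzarkov, T. Pantev and N.
Shepherd-Barron, Families of K3 surfaces, \textsl{J. Algebraic Geom.}
\textbf{7} (1998), 183--193.
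\bibitem[Br]{Br} J. H. Bruinier, Two applications of the curve lemma for
orthogonal groups, \textsl{Math. Nachr.} \textbf{274/275} (2004);
arXiv:math/0301102.
\bibitem[BK]{BK} J. H. Bruinier and U. K\"uhn, Integrals of automorphic Green's
functions associated to Heegner divisors, \textsl{Int. Math. Res. Not.} (2003),
1687--1729.
\bibitem[CG]{CG} J. Carlson and P. Griffiths, Infinitesimal variations of Hodge
structure and the global Torelli problem, in \textsl{Journ\'ees de
g\'eom\'etrie alg\'ebrique d'Angers}, 1980, 51--76.
\bibitem[CD]{CD} A. Clingher and C. Doran, Lattice polarized K3 surfaces and
Siegel modular forms, \textsl{Adv. Math.} \textbf{231} (2012), 172--212.
\bibitem[CMW1]{CMW1} A. Clingher, A. Malmendier and B. Williams, On the Vinberg
family of K3 surfaces, arXiv:2606.07849.
\bibitem[CMW2]{CMW2} A. Clingher, A. Malmendier and B. Williams, Orthogonal
modular forms and E-string limits for $U\oplus D_8(-1)$-polarized K3 surfaces,
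arXiv:2609.37420.
\bibitem[Do]{Do} R. Donagi, Generic Torelli for projective hypersurfaces,
\textsl{Compositio Math.} \textbf{50} (1983), 325--353.
\bibitem[Ku]{Ku} S. Kudla, Integrals of Borcherds forms, \textsl{Compositio
Math.} \textbf{137} (2003), 293--349.
\bibitem[La]{La} R. Laza, The moduli space of cubic fourfolds via the period
map, \textsl{Ann. of Math.} \textbf{172} (2010), 673--711.
\bibitem[LO]{LO} R. Laza and K. O'Grady, Birational geometry of the moduli
space of quartic K3 surfaces, \textsl{Compositio Math.} \textbf{155} (2019),
1655--1710.
\bibitem[Lo]{Lo} E. Looijenga, The period map for cubic fourfolds,
\textsl{Invent. Math.} \textbf{177} (2009), 213--233.
\bibitem[MY]{MY} S. Ma and K.-I. Yoshikawa, K3 surfaces with involution,
equivariant analytic torsion, and automorphic forms on the moduli space IV,
arXiv:1506.00437.
\bibitem[Ma]{Ma} K. Matsumoto, Theta functions on the bounded symmetric domain
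of type $I_{2,2}$ and the period map of a 4-parameter family of K3 surfaces,
\textsl{Math. Ann.} \textbf{295} (1993), 383--408.
\bibitem[MT1]{MT1} K. Matsumoto and T. Terasoma, Theta constants associated to
cubic threefolds, \textsl{J. Algebraic Geom.} \textbf{12} (2003), 741--775.
\bibitem[MT2]{MT2} K. Matsumoto and T. Terasoma, Thomae type formula for K3
surfaces given by double covers of the projective plane branching along six
lines, \textsl{J. Reine Angew. Math.} \textbf{669} (2012), 121--149.
\bibitem[Na]{Na} A. Nagano, Inverse period mappings of K3 surfaces and a
construction of modular forms for a lattice with the Kneser conditions,
arXiv:1903.01282.
\bibitem[Sa]{Sa} K. Sakai, F-theory on K3 surfaces and orthogonal modular
forms, arXiv:2609.10669.
\bibitem[To]{To} J. Thomae, Beitrag zur Bestimmung von $\theta(0,0,\dots,0)$
durch die Klassenmoduln algebraischer Funktionen, \textsl{J. Reine Angew.
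Math.} \textbf{71} (1870), 201--222.
\bibitem[V]{V} C. Voisin, Th\'eor\`eme de Torelli pour les cubiques de $\P^5$,
\textsl{Invent. Math.} \textbf{86} (1986), 577--601.
\bibitem[Z]{Z} S. Zucker, Hodge theory with degenerating coefficients: $L_2$
cohomology in the Poincar\'e metric, \textsl{Ann. of Math.} \textbf{109}
(1979), 415--476.
\end{thebibliography}
\end{document}
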